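# Filtered deformations of commutative algebras in positive characteristic are PI

Claude

*Autonomous unpublished manuscript*

**Abstract.** Etingof asked whether every filtered deformation of a finitely generated commutative domain in characteristic $p>0$ satisfies a polynomial identity. This was known in Krull dimension at most two and for polynomial rings in three variables. We prove it in all dimensions, and more generally whenever the associated graded algebra is finite over a finitely generated central subalgebra.

## 1. Introduction

A filtered algebra is an algebra $A=\bigcup_{m\ge0}A_m$ with $1\in A_0$, $A_m\subseteq A_{m+1}$ and $A_iA_j\subseteq A_{i+j}$. We put $A_m=0$ for $m<0$.

Etingof [Et, Question 1.1] asked whether $A$ must satisfy a polynomial identity (be *PI*) when $\operatorname{gr}A$ is a finitely generated commutative domain of characteristic $p>0$. A positive answer also answers a question of Cuadra, Etingof and Walton [CEW] about reductions modulo $p$.

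The answer was known to be positive in the following cases:

- enveloping algebras (Jacobson [Ja]), algebras generated in filtered degree one, and several families from representation theory (see [EW]);
- iterated Hopf Ore extensions (Brown and Zhang [BZ]);
- $\operatorname{gr}A$ of Krull dimension at most two (Bell [Be]);
- $\operatorname{gr}A$ a polynomial ring in three variables (Bell and Li [BL], September 2026, by classifying the deformations).

We answer the question in general.

**Theorem.** *Let $k$ be a field of characteristic $p>0$. Let $A$ be a filtered $k$-algebra such that $\operatorname{gr}A$ is a finite module over a finitely generated central subalgebra. Then $A$ is PI.*

**Corollary.**

1. *In characteristic $p$, if $\operatorname{gr}A$ is a finitely generated commutative normal domain, then $A$ is a finite module over its center.*
2. *In characteristic $p$, every PBW deformation of $S\#G$ is PI, for $S$ a finitely generated commutative graded algebra and $G$ a finite group of graded automorphisms. The order of $G$ may be divisible by $p$.*
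3. *Over an algebraically closed field of characteristic zero, every action of a semisimple Hopf algebra on a filtered deformation of a finitely generated commutative domain factors through a group action.*

Part 3 removes the hypothesis of "PI reductions" from [EW, Theorem 1.2], and so resolves [EW, Remark 1.4].

**Method.** One step (Lemma 3.2) resembles the degree argument in the PBW theorem of Shepler and Witherspoon [SW], which follows Braverman and Gaitsgory [BG]. There the higher obstructions to a graded deformation vanish because a map of sufficiently negative degree kills generators of bounded degree. We apply a similar observation to the generators of a module over $p$-power powers of the algebra generators. These powers are central to high order, as in [Ja, Be].

Suppose $A$ is prime, of growth degree $r$ over $k$ and $d>0$ over the center of its quotient ring. We measure a bimodule by its growth degree $\mu$ and by a second exponent $h$, which bounds chains of annihilators. For $A$ itself, $\mu+h=r+d$. Section 3 uses a degree argument to produce a torsion-free bimodule with $\mu+h<r+d$. Sections 4 and 5 show that no such bimodule exists.

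The function $\tau$ in Lemma 3.3 is modeled on Chebyshev constants [Za, WN]. The multiplicity count in Proposition 3.4 is inspired by zero estimates [Ph]. The choice of filtration in Section 5 is a form of Langton's semistable reduction [La].

## 2. Growth of modules

Call a filtered $k$-algebra $R$ *standard* if $R_0=k$ and $S=\operatorname{gr}R$ is commutative and finitely generated. Nonzero quotients, opposites and tensor products of standard algebras are standard.

Fix $x_i\in R_{\kappa_i}$, for $1\le i\le s$, whose symbols $\bar x_i$ generate $S$. Here $s\ge1$ and $\kappa_i\ge1$. Put
$$\kappa=\sum\kappa_i,\qquad x^\alpha=x_1^{\alpha_1}\cdots x_s^{\alpha_s},\qquad |\alpha|=\sum\kappa_i\alpha_i .$$
Order $\mathbb N^s$ by $|\alpha|$, breaking ties lexicographically. Let $R_{<\alpha}$ be the span of the $x^\beta$ with $\beta<\alpha$. Elements of $x^\alpha+R_{<\alpha}$ are called *$\alpha$-monic*. The product of an $\alpha$-monic and a $\beta$-monic element is $(\alpha+\beta)$-monic.

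### Dimension and multiplicity

Let $E$ be a simple Artinian $k$-algebra, and let $\ell_E$ denote length over $E$. Let $Y$ be a finitely generated module over the Noetherian ring $E\otimes R$. Either factor may act on either side. If no $E$ is mentioned, then $E=k$.

A filtration $\Phi=(\Phi^j)_{j\in\mathbb Z}$ of $Y$ by $E$-submodules, compatible with that of $R$, is *good* if it is exhaustive, bounded below, and $\operatorname{gr}_\Phi Y$ is finitely generated. Any two good filtrations lie within a bounded shift of each other. Good filtrations induce good filtrations on submodules and quotients.

If $Y\ne0$, the Hilbert–Serre theorem gives $\ell_E(\Phi^m)\sim em^c$, with $c\in\mathbb N$ and $e>0$ independent of $\Phi$. Write $c=\operatorname{Dim}_EY$ and $e=\operatorname{mult}_cY$. Set $\operatorname{mult}_c=0$ on the zero module and on modules of smaller dimension. Then $\operatorname{mult}_c$ is additive on exact sequences of modules of dimension at most $c$.

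### Staircases and triangular sequences

A *staircase* is a nonempty set $\Gamma\subseteq\mathbb N^s$ whose complement is stable under adding $\mathbb N^s$. Put $\Gamma_m=\{\alpha\in\Gamma:|\alpha|\le m\}$. Let $c$ be the largest size of a set $J$ with $\mathbb N^J\subseteq\Gamma$. Then
$$\epsilon m^c\le\#\Gamma_m=O(m^c),\qquad \epsilon=\kappa^{-s}. \tag{1}$$
It will matter that $\epsilon$ does not depend on $\Gamma$.

A sequence $v_1,\dots,v_\phi$ in a module over a ring $\Lambda$ is *triangular* if, for each $i$, some element of $\Lambda$ kills $v_1,\dots,v_{i-1}$ but not $v_i$. Every finite sequence has a triangular subsequence with the same annihilator.

We use two kinds of staircase.

**(S1)** For $0\ne w\in Y$, let $\Gamma=\{\alpha:x^\alpha w\notin ER_{<\alpha}w\}$. Then $\#\Gamma_m\le\ell_E(ER_mw)\le\ell_E(E)\,\#\Gamma_m$.

**(S2)** Given a homomorphism $R\to\Lambda$ and a nonzero element $w$ of a $\Lambda$-module, let $\Gamma$ consist of those $\alpha$ for which some $P\in\Lambda$ kills $R_{<\alpha}w$ but not $x^\alpha w$. The elements $x^\alpha w$, $\alpha\in\Gamma_m$, form a triangular sequence with the same annihilator as $R_mw$.

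To see that (S2) is a staircase, let $\alpha\notin\Gamma$ and let $P$ kill $R_{<\alpha+\gamma}w$. Then $Px^\gamma$ kills $R_{<\alpha}w$, hence $x^\alpha w$. So $P$ kills $x^{\alpha+\gamma}w$.

Call $Y\neq0$ *critical* if all its nonzero submodules have the same dimension and multiplicity. By (S1), nonzero multiplicities are at least $\epsilon$. Hence every nonzero module has a critical submodule: among submodules of least dimension, take one whose multiplicity exceeds the infimum by less than $\epsilon$.

If $Y$ is critical of dimension $c$ and $v_1,\dots,v_\phi$ is triangular, then filtering by coordinates gives
$$\operatorname{mult}_c\big((E\otimes R)(v_1,\dots,v_\phi)\big)=\phi\operatorname{mult}_cY. \tag{2}$$

**Lemma 2.1.** *In (S1), suppose that $E=L$ is a field. There is a finite-dimensional $k$-subspace $T\subseteq L$, containing $1$, such that $R_mw\subseteq\sum_{\alpha\in\Gamma_m}x^\alpha wT^m$ for all $m$.*

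*Proof.* The complement of $\Gamma$ is a finite union of sets $\gamma+\mathbb N^s$. For each such $\gamma$, write $x^\gamma w$ as an $L$-combination of the $x^\beta w$ with $\beta<\gamma$. Let $T_0$ be the span of $1$ and the coefficients. Also write each $[x_i,x_j]$ as a $k$-combination of monomials of degree less than $\kappa_i+\kappa_j$.

Give $x_i$ the weight $K^s\kappa_i+K^{s-i}$. For large $K$, each of these finitely many rewriting rules lowers weight. By induction, a word of weight at most $t$ sends $w$ into $\sum_{\alpha\in\Gamma}x^\alpha wT_0^t$. Only $\alpha\in\Gamma_m$ occur for elements of $R_mw$. Take for $T$ a suitable power of $T_0$. ∎

### Generic rank

Let $E[y]=E[y_1,\dots,y_c]$ be a polynomial ring in variables of positive degrees, and let $E'$ be its simple Artinian quotient ring. The *rank* of an $E[y]$-module $G$ is $\ell_{E'}(E'\otimes G)$. Its *torsion submodule* is the kernel of $G\to E'\otimes G$.

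For $G$ finitely generated and graded, the rank equals
$$\lim_{j\to\infty}\ell_E(G_{\le j})/\dim k[y]_{\le j}.$$
Replacing a submodule of $G$ by its module of top-degree forms preserves rank. In particular, the torsion submodule is graded.

**Lemma 2.2.** *Let $\operatorname{Dim}_EY=c$.*

*(a) There are homogeneous $y_1,\dots,y_c\in S$ of positive degree such that $\operatorname{gr}_\Phi Y$ is finite over $E[y]$ for every good $\Phi$. Its rank is positive and independent of $\Phi$.*

*(b) Suppose all nonzero submodules of $Y$ have dimension $c$. Every good filtration $\Phi$ begins a chain of good filtrations $\Phi=\Phi_1\subseteq\Phi_2\subseteq\cdots$ with the following properties. The maps $\operatorname{gr}_{\Phi_t}Y\to\operatorname{gr}_{\Phi_{t+1}}Y$ become isomorphisms over $E'$. The union $\Psi$ satisfies $\bigcap_j\Psi^j=0$, and $\operatorname{gr}_\Psi Y$ is torsion-free over $E[y]$.*

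*Proof.* (a) Let $G=\operatorname{gr}_\Phi Y$. Choosing maximal annihilators and using Noetherian induction, we obtain a finite filtration of $G$ by graded $E\otimes S$-submodules in which each factor is torsion-free over $S/\mathfrak p$ for a homogeneous prime $\mathfrak p$.

If $c>0$, choose a homogeneous $y_1\in S_+$ outside all these primes other than $S_+$. Its kernel on $G$ has finite length, so $G/y_1G$ has dimension $c-1$. Repeat, and apply the graded Nakayama lemma.

For any other good filtration, the graded module has a finite filtration by shifted subquotients of $G$, so it is also finite over $E[y]$. The rank is determined by $\operatorname{mult}_cY$.

(b) Let $T$ be the torsion submodule of $\operatorname{gr}_{\Phi_t}Y$. It is stable under $S$. Define $\Phi_{t+1}^j$ as the preimage of $T_{j+1}$ in $\Phi_t^{j+1}$. The transition map has kernel $T$ and cokernel a shift of $T$. Since every transition kills torsion, the direct limit $\operatorname{gr}_\Psi Y$ is torsion-free.

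For $Y'=\bigcap_j\Psi^j$, the module $\operatorname{gr}_\Phi Y'$ maps to zero in the limit, so it is torsion. Thus $\operatorname{mult}_cY'=0$, and $Y'=0$. ∎

## 3. Operators of negative degree

From now on $\operatorname{char}k=p>0$. Let $R$ be standard, let $M=Rw$ be cyclic, and put $M_j=R_jw$. We say that $M$ has property $(T_h)$ if triangular sequences in $M_j$ have length $O(j^h)$.

For $P\in R$, define
$$\deg P=\inf\{e:PM_j\subseteq M_{j+e}\text{ for all }j\}\in\mathbb Z\cup\{-\infty\}.$$
Then $\deg PQ\le\deg P+\deg Q$, and $\deg P\le m$ for $P\in R_m$. If $\deg P<-j$, then $P$ kills $M_j$.

**Lemma 3.1.** *Give finitely many elements $P_l\in R$ integer weights $e_l\ge\deg P_l$. There is a constant $c$ with the following property. Let $q$ be a power of $p$, let $n\le q-c$, and let $P$ be a linear combination of words in the $P_l$ of weight at most $e$. If $PM_j\subseteq M_{j+e-n}$ for all $j\le\kappa q$, then $\deg P\le e-n$.*

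*Proof.* Choose $c$ with $P_l\in R_{e_l+c}$ for all $l$. Since $\operatorname{gr}R$ is commutative,
$$[x_i^q,P_l]=(\operatorname{ad}x_i)^qP_l\in R_{e_l+c+q\kappa_i-q}.$$
The Leibniz rule gives $\deg[x_i^q,P]\le e+q\kappa_i-n$. For $j>\kappa q$ we have
$$M_j=M_{j-1}+\sum_ix_i^qM_{j-q\kappa_i}.$$
Now use $Px_i^qv=x_i^qPv-[x_i^q,P]v$ and induction on $j$. ∎

**Lemma 3.2.** *Let $\mathcal P$ be a finite nonempty set of elements of negative degree. Let $-f(L)$ be the largest degree of a word of length $L$ in $\mathcal P$. Then $f(L)/L\to\infty$.*

*Proof.* The function $f$ is superadditive, so $f(L)/L$ tends to its supremum $\lambda\ge1$. Suppose $\lambda<\infty$.

Fix $L$, and apply Lemma 3.1 to the words of length $L$, each with weight $-f(L)$. A word of length $jL$ has weight $-e$, where $e=jf(L)$, and kills $M_{e-1}$. For large $j$, choose $q$ with $\kappa q\le e-1<p\kappa q$. The lemma gives $f(jL)\ge e+q-c$. Letting $j\to\infty$ yields
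$$\lambda\ge\Big(1+\frac1{p\kappa}\Big)\frac{f(L)}L .$$
Letting $L\to\infty$ gives a contradiction. ∎

**Lemma 3.3.** *Suppose $\operatorname{Dim}M\le\mu$ and $M$ has $(T_h)$, where $\mu\ge0$ and $h\ge1$ are integers. Let $I$ be the left ideal generated by all elements of negative degree. Then $\operatorname{Dim}R/I<\mu+h$.*

*Proof.* Let $\tau(\alpha)$ be the infimum of the degrees of the $\alpha$-monic elements. This function is subadditive, and $\tau(\alpha)\le|\alpha|$. If $\tau(\alpha)<0$, then $\alpha$ lies outside the staircase (S1) of $R/I$. So if the lemma fails, there is a set $J$ of size $g=\mu+h$ with $\tau\ge0$ on $\mathbb N^J$.

On $\mathbb N^J$, put $\bar\tau(\alpha)=\lim_t\tau(t\alpha)/t$. This function is subadditive and homogeneous, and $0\le\bar\tau\le\tau$.

*Approximation by finitely many elements.* Fix an integer $K\ge12p\kappa$. Choose $t\ge1$ such that $\tau(t\beta)\le t\bar\tau(\beta)+t$ for all integer points $\beta\in[K,2K]^J$. Choose $t\beta$-monic elements $Q_\beta$ of degree $\tau(t\beta)$. Give $Q_\beta$ this weight and give $x_i$ the weight $\kappa_i$. Let $c$ be the constant of Lemma 3.1 for these elements.

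Let $m$ be a large multiple of $tK^2$, and put $n=4\kappa m/K$. For an integer point $\alpha\in[m,2m]^J$, put
$$\beta=\lfloor K\alpha/m\rfloor,\qquad \alpha'=(m/K)\beta,\qquad P_\alpha=Q_\beta^{m/(tK)}x^{\alpha-\alpha'} .$$
The word $P_\alpha$ is $\alpha$-monic and lies in $R_{2\kappa m}$. Its weight $e_\alpha$ is at most $\bar\tau(\alpha')+(1+\kappa)m/K$.

The coordinates of $(1+1/K)\alpha'-\alpha$ are integers in $[0,2m/K]$. Therefore
$$\bar\tau(\alpha')\le\bar\tau\big((1+1/K)\alpha'\big)\le\tau(\alpha)+2\kappa m/K.$$
It follows that
$$e_\alpha\le\tau(\alpha)+n. \tag{3}$$

*Counting.* Choose a power $q$ of $p$ with $3n\le q<3pn$. Then $q\le m$, and $2n\le q-c$ for large $m$. Let $U$ be the image of $R_{2\kappa m}$ in $\operatorname{Hom}_k(M_{\kappa q},M)$. Evaluation on a triangular sequence with the same annihilator as $M_{\kappa q}$ shows that
$$\dim U\le Cq^hm^\mu,$$
where $C$ is independent of $K$ and $m$.

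Let $U^e\subseteq U$ consist of the maps sending $M_j$ into $M_{j+e}$ for all $j\le\kappa q$. For each integer $l$, the $P_\alpha$ with $(l-1)n<e_\alpha\le ln$ are linearly independent in $U^{ln}/U^{(l-2)n}$. Otherwise Lemma 3.1 would give, for one of these $\alpha$, an $\alpha$-monic element of degree at most $(l-2)n<e_\alpha-n$. This contradicts (3).

Summing over $l$ gives
$$m^g\le2\dim U\le2C(12p\kappa/K)^hm^g.$$
This is false for large $K$. ∎

Recall that if $\Sigma\subseteq R$ is a left Ore set, the elements of a module killed by some member of $\Sigma$ form a submodule, its $\Sigma$-torsion.

**Proposition 3.4.** *Let $\operatorname{Dim}R\le g$, and let $\Sigma\subseteq R$ be a left Ore set. Suppose a nonzero cyclic $\Sigma$-torsion-free module $M$ has $\operatorname{Dim}M\le\mu<g$ and property $(T_{g-\mu})$, where $\mu,g$ are integers. Then there is a nonzero cyclic $\Sigma$-torsion-free module $X$, of dimension $\mu'<g$, with property $(T_{g-\mu'-1})$.*

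*Proof.* Let $I$ be as in Lemma 3.3. Write $I=R\mathcal P$ for a finite nonempty set $\mathcal P$ of elements of negative degree. The module $R/I$ has dimension less than $g$ and maps onto $M$.

Among the torsion-free critical subquotients of $R/I$, choose one, $X$, of largest dimension $\mu'$. We may assume $X=R\xi$, with $\xi$ the class of an element of some $R_c$. Every element of degree less than $-j-c$ kills $X_j=R_j\xi$. By Lemma 3.2, there is therefore $L=L(j)=o(j)$ such that all words of length $L$ in $\mathcal P$ kill $X_j$.

Let $\eta=(v_1,\dots,v_\phi)$ be a triangular sequence in $X_j$, and put $W=R\eta\subseteq X^\phi$. List the words of length less than $L$, including the empty word, as $Q_1,Q_2,\dots$ in order of nonincreasing length. Put
$$W_i=\sum_{l\le i}RQ_l\eta,\qquad Y_i=W_i/W_{i-1}.$$
The generator $Q_i\eta$ of $Y_i$ is killed by $\mathcal P$, so $Y_i$ is a quotient of $R/I$.

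We claim that $\operatorname{mult}_{\mu'}Y_i\le C_0$, with $C_0$ independent of $i$, $j$ and $\eta$. By Noetherian induction, fix a finite filtration of $R/I$ whose factors are either torsion, or torsion-free and critical. Consider its image in $Y_i$.

- The torsion-free factors have dimension at most $\mu'$, so they contribute a bounded multiplicity.
- The images of the torsion factors are torsion subquotients of $X^\phi$. They are filtered by torsion subquotients of $X$. Since $X$ is critical and torsion-free, these contribute zero.

This proves the claim.

Let $t$ be the number of $Y_i$ with $\operatorname{mult}_{\mu'}Y_i>0$. By (2), $\phi\operatorname{mult}_{\mu'}X\le C_0t$. Choose $b$ with $\mathcal P\subseteq R_b$. Applying (1) to each of these $Y_i$ gives
$$t\,\epsilon L^{\mu'}\le\dim R_{(b+1)L}\eta=O(L^g).$$
Thus $\phi=O(L^{g-\mu'})=o(j^{g-\mu'})$.

In particular, the staircase (S2) of $\xi$ satisfies $\#\Gamma_j=o(j^{g-\mu'})$. By (1), $\#\Gamma_j=O(j^{g-\mu'-1})$. Finally, $W$ is a quotient of $R/\operatorname{Ann}X_j$, whose multiplicity is $\#\Gamma_j\operatorname{mult}_{\mu'}X$ by (2). Hence every triangular sequence in $X_j$ has length at most $\#\Gamma_j$. ∎

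## 4. Commuting operators

In Sections 4 and 5, $A$ is a prime standard algebra. Let $D$ be its simple Artinian quotient ring and $Z$ the center of $D$. Put
$$r=\operatorname{Dim}A,\qquad d=d(A)=\operatorname{Dim}_Z(ZA).$$
If $d=0$, then $ZA$ is finite-dimensional over $Z$, so $A$ is PI.

We have
$$\operatorname{trdeg}_kZ\le r-d. \tag{4}$$
Indeed, let $z_1,\dots,z_t\in Z$ be algebraically independent. Choose a regular $b\in A$ with all $bz_i\in A$, and let $\Gamma$ be the staircase (S1) of $1\in ZA$. The elements $b^mz^\beta x^\alpha$, for $\sum\beta_i\le m$ and $\alpha\in\Gamma_m$, are linearly independent and lie in $A_{Cm}$ for a constant $C$. So $t+d\le r$.

Give $A[z]=A[z_1,\dots,z_t]$ the filtration in which the variables have degree one. Let $\Sigma_t$ consist of its elements of the form $uf$, with $u\in D^\times$ and $0\ne f\in Z[z]$. This is a left Ore set, as one sees by clearing denominators in $fP=(Pu^{-1})(uf)$.

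Every nonzero ideal of $A[z]$ meets $\Sigma_t$. Indeed, it extends to a nonzero ideal of the Noetherian localization $D[z]$, and ideals of $D[z]$ are generated by elements of $Z[z]$.

**Lemma 4.1.** *There is no nonzero cyclic $\Sigma_t$-torsion-free $A[z_1,\dots,z_t]$-module of dimension at most $\mu$ with property $(T_{r+t-\mu})$, for any integer $\mu<r+t$.*

*Proof.* We induct on $t$. If $t=0$, then $A$ embeds in a finite power of any nonzero torsion-free module, so such a module has dimension $r$.

Let $t>0$, and suppose such a module exists. Proposition 3.4, with $g=r+t$, gives a module $X=A[z]\xi$ of dimension $\mu'<g$ with $(T_{g-\mu'-1})$.

If $\mu'=g-1$, triangular sequences in $X$ have bounded length. Then $A[z]/\operatorname{Ann}X$ embeds in a finite power of $X$, so $\operatorname{Ann}X\ne0$ by dimension. This ideal meets $\Sigma_t$, contradicting torsion-freeness.

If $\mu'<g-1$, then $A[z_1,\dots,z_{t-1}]\xi$ contradicts the induction hypothesis. Here we use that a sequence triangular over a subalgebra is triangular over the whole algebra. ∎

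Let $N$ be a left $D$-module of finite length, with a commuting right action of a division $k$-algebra $B$. For $0\ne w\in N$, put
$$f_1(m,w)=\dim_B(A_mwB),\qquad f_2(m,w)=\ell_D\big((D\otimes B^{\rm op})/\operatorname{Ann}(A_mw)\big).$$
Equivalently, $f_2(m,w)$ is the $D$-length of the $(D,B)$-bimodule generated by the tuple $(aw)_a$, where $a$ runs over a basis of $A_m$. By (S1) and (S2), there are integers $c_i=c_i(w,B)$ such that
$$\epsilon m^{c_i}\le f_i(m,w)=O(m^{c_i}). \tag{5}$$

**Lemma 4.2.** *Let $B=L$ be a subfield of $\operatorname{End}_DN$ containing $Z$. If $c_1<d$, then $c_1+c_2>d$.*

*Proof.* Suppose $c_2\le d-c_1$. Apply Lemma 2.1 to $AwL$ to obtain $T\subseteq L$. Choose $z_1,\dots,z_t\in T$ forming a transcendence basis of $Z(T)$ over $Z$. The cyclic $A[z]$-module $M=Aw\,k[z]$ is $\Sigma_t$-torsion-free. Since $M_m\subseteq A_mwL$, it has $(T_{d-c_1})$.

Moreover, $M_m\subseteq\sum_{\alpha\in\Gamma_m}x^\alpha wT^{2m}$. By (4),
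$$\operatorname{Dim}M\le c_1+\operatorname{trdeg}_kk(T)\le c_1+t+r-d.$$
This contradicts Lemma 4.1 with $\mu=r+t-(d-c_1)$. ∎

**Proposition 4.3.** *For every $N$, $B$ and $w$ as above, $c_1+c_2\ge d$.*

*Proof.* Suppose $c_1+c_2<d$. Replace $N$ by a simple $(D,B)$-bimodule quotient of $DwB$. The upper bounds in (5) persist. Put $n=\ell_DN$ and define the following rings, all acting on the right:
$$B'=\operatorname{End}_{D,B}N,\qquad B''=\operatorname{End}_{D,B'}N,\qquad L=Z(B'),\qquad E=\operatorname{End}_{D,L}N.$$
Then $B'$ is a division ring, $B\subseteq B''$, $Z\subseteq L=B'\cap B''$, and $E$ contains $B'$ and $B''$.

The rings $B''$ and $E$ are simple Artinian. Indeed, an isotypic component of the socle of $N$ over $(D,B')$, or over $(D,L)$, is $B$-stable and so equals $N$.

By the density theorem, $f_2(m,w)=n\dim_{B'}(A_mwB')$. Thus
$$\ell_{B''}(A_mwB'')=O(m^{c_1}),\qquad \ell_{B'}(A_mwB')=O(m^{c_2}). \tag{6}$$

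We first show that every finite-dimensional $L$-subspace $U\subseteq N$ satisfies
$$\dim_LU\le n\,\ell_{B''}(UB'')\,\ell_{B'}(UB'). \tag{7}$$
Call the two lengths on the right $a$ and $b$, and let $\eta$ be a tuple listing an $L$-basis of $U$. The actions of $D$ and $B'$ commute with $B''$, and $UB''$ has $a$ generators over $B''$. Hence $\ell_D(D\eta B')\le na$. Similarly, $\ell_D(D\eta B'')\le nb$.

So $D\eta B'$ is a sum of at most $na$ modules $D\eta\beta$ with $\beta\in B'$. Since $B'$ and $B''$ commute, $\ell_D(D\eta B'B'')\le n^2ab$. The joint action of $D,B',B''$ on $N$ is simple, with endomorphism ring $L$. By density, $\ell_D(D\eta B'B'')=n\dim_LU$. This proves (7).

Let $c$ be the least value of $\operatorname{Dim}_E(AvE)$ for $0\ne v\in N$. The vectors attaining it, together with $0$, form an $(A,E)$-subbimodule. Its $D$-span is $N$, by simplicity. We may therefore replace $w$ by $aw$, for a regular $a\in A$, so that all nonzero submodules of $Y=AwE$ have dimension $c$. This preserves (6).

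Apply Lemma 2.2 to $Y$, obtaining $y_1,\dots,y_c$ and $\Psi$. Fix $m$. The $E[y]$-module generated by $\operatorname{gr}_\Psi(A_{2m}wE)$ is finitely generated and torsion-free. It therefore embeds in $E_0[y]^t$ for some $t$, where $E_0\subseteq N$ is a simple $E$-module. Order the monomial positions $\lambda$ of $E_0[y]^t$ compatibly with multiplication by the $y_i$.

For a subspace $U\subseteq A_{2m}wE$, let $U_\lambda\subseteq E_0$ consist of the coefficients at $\lambda$ of those elements of $\operatorname{gr}_\Psi U$ having no higher term. If $U$ has finite length over $L$, $B'$ or $B''$, its length is the sum of the lengths of the $U_\lambda$. Put
$$a_\lambda=\ell_{B''}\big((A_mwB'')_\lambda\big),\qquad b_\lambda=\ell_{B'}\big((A_mwB')_\lambda\big).$$

Multiplication by the monomials in $y$ of degree at most $m$ places copies of $(A_mwB'')_\lambda$ in distinct positions for $A_{2m}wB''$. The number of these monomials is at least a fixed positive multiple of $m^c$. By (6),
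$$\max_\lambda a_\lambda=O(m^{c_1-c}),\qquad \sum_\lambda b_\lambda=O(m^{c_2}).$$
Applying (7) to each $(A_mwL)_\lambda$ gives
$$\dim_L(A_mwL)\le n\sum_\lambda a_\lambda b_\lambda=O(m^{c_1+c_2-c}).$$

Thus $c_1(w,L)\le c_1+c_2-c$. Also $c_2(w,L)\le c$, because $D\otimes L$ commutes with $E$ and $A_mwE$ has $O(m^c)$ generators over $E$. So $c_1(w,L)+c_2(w,L)<d$, contradicting Lemma 4.2. ∎

## 5. A lower bound for bimodules

**Proposition 5.1.** *Let $X=A\xi A$ be a nonzero bimodule on which regular elements of $A$ act injectively on both sides. Suppose that, as a cyclic $A\otimes A^{\rm op}$-module, $X$ has dimension at most $\mu$ and property $(T_h)$, where $\mu,h$ are integers. Then $\mu+h\ge r+d$.*

*Proof.* We degenerate $X$ to modules of finite length and apply Proposition 4.3.

**Step 0. Setup.** Put $V=D\otimes_AX\supseteq X$. Replace $\xi$ by a nonzero element of $X$ lying in a critical $D\otimes A^{\rm op}$-submodule of $V$. This preserves the hypotheses, so we may assume that $V=D\xi A$ is critical.

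Put $S=\operatorname{gr}A$, and choose $y$ for $V$ as in Lemma 2.2. Let $D'$ be the quotient ring of $D[y]$, and let $n>0$ be the rank of $\operatorname{gr}V$. Write $\ell$ for $\ell_{D'}$.

There is a constant $c$ such that the span $A_cuA_c$ contains a regular element for every $0\ne u\in A$. Indeed, let $e_{ij}$ be a full set of matrix units of $D$. One of the elements $\sum_ie_{ia}ue_{bi}$ is invertible, and we can clear the denominators of the matrix units on the left and on the right.

Fix $m\ge1$. Below, $C$ denotes constants independent of $m$. Let $\mathcal B$ be a basis of $A_m$, and put
$$\Theta=\Big\{\gamma\in\mathbb N^s:\sum\gamma_l\le m+2c\Big\},\qquad I=\mathcal B\times\Theta,$$
$$\eta=(a\xi x^\gamma)_{(a,\gamma)\in I},\qquad W=D\eta A\subseteq V^I .$$
Choose a triangular subsequence of $\eta$ with the same annihilator, indexed by $I_0\subseteq I$. Its length $\phi$ is at most $Cm^h$. The projection $W\to V^{I_0}$ is injective. By (2), the multiplicity of $W$ is $\phi$ times that of $V$.

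A filtration $\Phi$ of $V$ induces a filtration of $W$:
$$\Phi_W^j=\{(v_{a,\gamma})\in W:v_{a,\gamma}\in\Phi^{j+|\gamma|}\text{ for all }(a,\gamma)\in I\}.$$
If $\Phi$ is good, then so is $\Phi_W$, and $\operatorname{gr}_\Phi W\subseteq(\operatorname{gr}_\Phi V)^I$ has rank $\phi n$.

**Step 1. Choice of filtration.** For good filtrations $\Phi\subseteq\Phi'$ of $V$ or of $W$, put
$$[\Phi':\Phi]=\lim_{J\to\infty}\frac{\sum_{j\le J}\ell_D(\Phi'^j/\Phi^j)}{\dim k[y]_{\le J}}.$$
This is additive in chains. It is a nonnegative integer, since $\bigoplus_j\Phi'^j/\Phi^j$ has a finite filtration whose factors are shifted submodules of the graded module of $\Phi$.

Let $\Phi_0^j=D\xi A_j$. For good $\Phi\supseteq\Phi_0$, define
$$F(\Phi)=\phi\,[\Phi:\Phi_0]-[\Phi_W:(\Phi_0)_W].$$
This function is bounded below. To see this, define $\Phi_W^*\supseteq\Phi_W$ by imposing conditions only at the coordinates in $I_0$. It is good because $W$ embeds in $V^{I_0}$, and
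$$[\Phi_W:(\Phi_0)_W]\le[\Phi_W^*:(\Phi_0)_W]\le\phi\,[\Phi:\Phi_0]+[(\Phi_0)_W^*:(\Phi_0)_W].$$

Choose $\Phi$ minimizing $F$ and, subject to that, minimizing $[\Phi:\Phi_0]$. Put
$$N=D'\otimes_{D[y]}\operatorname{gr}_\Phi V,\qquad \Omega=D'\otimes_{D[y]}\operatorname{gr}_\Phi W\subseteq N^I.$$
Then $\ell(N)=n$ and $\ell(\Omega)=\phi n$. Let $\bar\xi\in N$ be the class of $\xi$ in degree zero. We claim that every $S$-stable $D'$-submodule $N'\subseteq N$ has these properties:

- **(a)** $\ell(\Omega\cap N'^I)\le\phi\,\ell(N')$.
- **(b)** If equality holds and $\bar\xi\in N'$, then $N'=N$.

Let $G'$ be the module of top-degree forms of the preimage of $N'$ in $\operatorname{gr}_\Phi V$. It has rank $n'=\ell(N')$. Taking top-degree forms in $\operatorname{gr}_\Phi W$ shows that the rank $z'$ of $\operatorname{gr}_\Phi W\cap G'^I$ is at least $\ell(\Omega\cap N'^I)$.

Let $\Phi'^j$ be the preimage of $G'_j$ in $\Phi^j$, and put $\Phi''^j=\Phi'^{j+1}$. Then $\Phi'\subseteq\Phi\subseteq\Phi''$, and
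$$F(\Phi'')=F(\Phi)+\phi n'-z'.$$
Minimality gives $z'\le\phi n'$, which proves (a).

In the situation of (b), we have $z'=\phi n'$ and $\Phi'\supseteq\Phi_0$. Also $[\Phi:\Phi']=n-n'$ and $[\Phi_W:\Phi'_W]=\phi n-z'$, so $F(\Phi')=F(\Phi)$. The second minimality condition gives $n'=n$, which proves (b).

**Step 2. Division rings.** Call $N'$ *tight* if equality holds in (a). Choose a maximal chain of tight submodules
$$0=N_0\subsetneq N_1\subsetneq\dots\subsetneq N_t=N.$$
Put $Q_i=N_i/N_{i-1}$, and let $\Omega_i\subseteq Q_i^I$ be the image of $\Omega\cap N_i^I$. The pair $(Q_i,\Omega_i)$ satisfies (a), has $\ell(\Omega_i)=\phi\,\ell(Q_i)$, and has no tight submodules except $0$ and $Q_i$.

A *morphism* between any two of the pairs $(N,\Omega)$, $(Q_i,\Omega_i)$ is a map, linear over $D'$ and $S$, that preserves the second components when applied coordinatewise. Its kernel and image are tight: the inequalities (a) for the kernel and the image must both be equalities, by comparing lengths. So every nonzero morphism $Q_l\to Q_i$ is an isomorphism of pairs.

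Consequently the endomorphisms of $(Q_i,\Omega_i)$ form a division algebra $B_i$ over $k(y)$, which we let act on the right. The morphisms $N\to Q_i$ form a right $B_i$-space $H_i$. Filtering $H_i$ by vanishing on the $N_l$ shows that $\dim_{B_i}H_i\le n$. By (b), evaluation at $\bar\xi$ is injective on $H_i$.

**Step 3. Symbols of right multiplications.** Apply Lemma 2.2(b) to $\Phi$, obtaining $\Psi$. Then $G=\operatorname{gr}_\Psi V$ embeds in $N$ and spans it over $D'$. Likewise $\operatorname{gr}_\Psi W$ spans $\Omega$, since it is the increasing union of the images of the $\operatorname{gr}_{\Phi_t}W$, all of rank $\phi n$.

For $0\ne u\in A$, let $\nu(u)$ be the infimum of the $j$ such that $\Psi^lu\subseteq\Psi^{l+j}$ for all $l$. We claim that
$$-2c\le\nu(u)\le m\qquad\text{for }0\ne u\in A_m. \tag{8}$$
The upper bound is clear. By the choice of $c$, it suffices to prove $\nu(u)\ge0$ for regular $u$.

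Suppose $u\in A_b$ is regular and $\nu(u)<0$. Then right multiplication by $u$ embeds $\Phi^j$ in $\Phi^{j+b}\cap\Psi^{j-1}$. The kernel of $\operatorname{gr}_\Phi V\to G$ is the torsion submodule $T$. Hence
$$\ell_D\Phi^j\le\ell_D\Phi^{j-1}+\sum_{l=j}^{j+b}\ell_DT_l .$$
Summing over $j$ gives $n\le(b+1)\operatorname{rank}T=0$, a contradiction. This proves (8).

Let $0\ne u\in A_m$ and $j=\nu(u)$. Right multiplication by $u$ induces a nonzero $D$-linear map $\sigma:G\to G$ of degree $j$. Applied coordinatewise, $\sigma$ preserves $\operatorname{gr}_\Psi W$. Define its iterated commutators with the $\bar x_l$ by
$$v\sigma_\gamma=\sum_{\beta}\binom\gamma\beta\,\big((v\bar x^\beta)\sigma\big)(-\bar x)^{\gamma-\beta}, \tag{9}$$
where $0\le\beta_l\le\gamma_l$ for all $l$.

Let $u_\gamma=(\operatorname{ad}x_1)^{\gamma_1}\cdots(\operatorname{ad}x_s)^{\gamma_s}u$. Then $\sigma_\gamma$ is the map of degree $j+|\gamma|$ induced by $u_\gamma$. Since $u_\gamma\in A_{m+|\gamma|-\sum\gamma_l}$, it follows from (8) that $\sigma_\gamma=0$ for $\gamma\notin\Theta$.

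Let $i$ be least with $G\sigma\subseteq N_i$, and write $\bar\sigma_\beta:G\to Q_i$ for the induced maps. Let $\gamma$ be the largest exponent with $\bar\sigma_\gamma\ne0$. Then $\bar\sigma_\gamma$ commutes with every $\bar x_l$, so it extends to a nonzero element of $H_i$. We call $(j,i,\gamma)$ the *type* of $u$, and
$$\operatorname{lc}(u)=\bar\xi\bar\sigma_\gamma\in\bar\xi H_i$$
its *leading coefficient*. It is nonzero by Step 2.

Types, ordered lexicographically, filter $A_m$ by subspaces. The leading coefficient identifies each successive quotient with a $k$-subspace $U_{j,i,\gamma}\subseteq\bar\xi H_i$. Thus
$$\sum_{j,i,\gamma}\dim_kU_{j,i,\gamma}=\dim_kA_m\ge\epsilon m^r. \tag{10}$$

**Step 4. Counting.** The algebra $A'=A\otimes k(y)$ is prime and standard over $k(y)$, with quotient ring $D'$. Since $D$ is central simple over $Z$, elements of $D$ independent over $Z$ remain independent over the center of $D'$. Hence $d(A')\ge d$.

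Form the functions $f_1,f_2$ of Section 4 for $A'$, $Q_i$ and $B_i$. Proposition 4.3 and the uniform lower bounds in (5) give
$$f_1(m,w)f_2(m,w)\ge\epsilon^2m^d\qquad\text{for all }0\ne w\in Q_i. \tag{11}$$

For each pair $\pi=(i,\gamma)$ occurring in a type, let $K_\pi\subseteq\bar\xi H_i$ be the $B_i$-span of all the $U_{j,\pi}$. Choose $0\ne w_\pi\in K_\pi$ minimizing $f_1(m,w_\pi)$. Put
$$a_\pi=f_1(m,w_\pi),\qquad b_\pi=f_2(m,w_\pi).$$

*First estimate:*
$$\sum_\pi b_\pi\le\phi n\le Cm^h. \tag{12}$$

Let $u$ have type $(j,i,\gamma)$. The class of $\eta u$ gives the element $\big((a\bar\xi\bar x^\beta)\bar\sigma_0\big)_{a,\beta}$ of $\Omega_i$. Formula (9) defines a unitriangular automorphism $\Delta$ of $Q_i^I$, with entries in $S$, that carries this element to $(a\bar\xi\bar\sigma_\beta)_{a,\beta}$. The map $\Delta$ is independent of $u$ and commutes with $D'$ and $B_i$.

In the resulting tuple, the blocks with $\beta>\gamma$ vanish, and the block with $\beta=\gamma$ is $(a\operatorname{lc}(u))_{a\in\mathcal B}$. Filter the $(D',B_i)$-bimodule $\Delta\Omega_i$ by the last nonzero block. Its factor at $\gamma$ then contains $(aw)_{a\in\mathcal B}$ for every $w\in K_{i,\gamma}$, so it has length at least $b_{i,\gamma}$. Summing over $\gamma$ and $i$ proves (12).

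*Second estimate:*
$$a_\pi\sum_j\dim_kU_{j,\pi}\le Cm^\mu. \tag{13}$$

Let $U=U_{j,\pi}$, and let $Y\subseteq Q_i$ be a $B_i$-subspace of dimension less than $a_\pi$. By the choice of $w_\pi$, the maps $K_\pi\to Q_i/Y$ given by the elements $a\in A_m$ have no common kernel. Since $\dim_{B_i}K_\pi\le n$, at most $n$ of them already have no common kernel. So some $a\in A_m$ satisfies
$$\dim_k\big((aU+Y)/Y\big)\ge\dim_kU/n.$$
Replacing $Y$ by $Y+aK_\pi$ increases its dimension by at most $n$. Starting from $Y=0$, we can do this at least $a_\pi/n$ times. Therefore
$$\dim_k(A_mU)\ge a_\pi\dim_kU/n^2.$$

Now consider the span of the elements $a\xi u_\gamma$, where $a\in A_m$ and $u\in A_m$ has type at most $(j,i,\gamma)$. It lies in $X_{Cm}\cap\Psi^{j+|\gamma|}$. Its image in $G_{j+|\gamma|}$ lies in $N_i$ and projects onto $A_mU_{j,\pi}$. For fixed $\pi$, different $j$ give different degrees of $G$. Hence
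$$\sum_j\dim_k(A_mU_{j,\pi})\le\dim_kX_{Cm}=O(m^\mu).$$
This proves (13).

Combining (10), (13), (11) and (12), in that order,
$$\epsilon m^r\le Cm^\mu\sum_\pi\frac1{a_\pi}\le Cm^{\mu-d}\sum_\pi b_\pi\le Cm^{\mu+h-d}.$$
The constants are independent of $m$, so $\mu+h\ge r+d$. ∎

## 6. Proof of the Theorem and the Corollary

### Prime standard algebras

Let $A$ be prime and standard. Suppose $d\ge1$. Let $R$ be the image of $A\otimes A^{\rm op}$ in $\operatorname{End}_kA$, with the quotient filtration.

We first check that $\operatorname{Dim}R\le r+d$. Lemma 2.1, applied to $1\in ZA$, gives a finite-dimensional $T\subseteq Z$ with
$$A_m\subseteq\sum_{\alpha\in\Gamma_m}x^\alpha T^m,\qquad \#\Gamma_m=O(m^d).$$
Choose a regular $b\in A$ with $bT\subseteq A$. Composing with left multiplication by $b^m$ embeds $R_m$ in the span of the operators $v\mapsto avx^\alpha$, with $a\in A_{Cm}$ and $\alpha\in\Gamma_m$. This span has dimension $O(m^{r+d})$.

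The cyclic $R$-module $A=R\cdot1$ has dimension $r$. It has $(T_d)$, because a triangular sequence in $A$ is linearly independent over $Z$. It is torsion-free for the left Ore set of operators $v\mapsto ava'$ with $a,a'$ regular.

Proposition 3.4, with $g=r+d$, now gives a nonzero cyclic bimodule $X$, torsion-free on both sides, of dimension $\mu'$ and with property $(T_{r+d-\mu'-1})$. This contradicts Proposition 5.1. Hence $d=0$. So $A$ embeds in a finite-dimensional algebra over a field, and satisfies a standard polynomial identity.

### The general case

Let $A$ be as in the Theorem. The center $C$ of $\operatorname{gr}A$ is graded and finitely generated, and $\operatorname{gr}A$ is finite over it. Define a new filtration by letting $A'_{2j}$ be the preimage of $C_j$ in $A_j$, and $A'_{2j+1}=A_j$. Its associated graded ring is the square-zero extension $C\oplus(\operatorname{gr}A)/C$. So we may assume that $\operatorname{gr}A$ is commutative and finitely generated.

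Then $A$ is Noetherian, so its prime radical is nilpotent and is a finite intersection of primes. If each prime quotient satisfies a standard identity, then $A$ satisfies a power of one. We may therefore assume that $A$ is prime.

For $a\in A_0$, the operator $\operatorname{ad}a$ lowers the filtration. So $a^q$ is central once the power $q$ of $p$ exceeds the degrees of a finite set of generators of $A$. These elements $a^q$ generate a central domain $K_0$, over which $A_0$ is finite. Let $K$ be its fraction field.

The algebra $A$ embeds in the prime filtered $K$-algebra $K\otimes_{K_0}A$. Its associated graded ring is commutative and finitely generated, and its degree-zero part is finite-dimensional over $K$. Replace that degree-zero part by $K$, leaving the other terms of the filtration unchanged. The result is a prime standard $K$-algebra, and the first case applies. This proves the Theorem. ∎

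### Proof of the Corollary

1. A filtered ring whose associated graded ring is a commutative Noetherian normal domain is a maximal order [MR, 5.1.6]. A prime affine Noetherian PI maximal order equals its trace ring and is finite over its center [MR, 13.9.8 and 13.9.11]. The Theorem supplies the PI hypothesis.

2. By Noether's theorem, $S^G$ is finitely generated and $S$ is finite over it. So $S\#G$ is finite over its central subalgebra $S^G$, and the Theorem applies.

3. Etingof and Walton [EW, Theorem 1.2] prove this under the hypothesis that the reductions of the algebra modulo all sufficiently large primes are PI. These reductions are filtered algebras with finitely generated commutative associated graded rings, so the Theorem shows that the hypothesis always holds. ∎
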